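\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\one{\mathbf 1}
\def\bw{\mathbf w}
\def\bD{\boldsymbol\Delta}
\def\out{\mathrm{out}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Fluctuating hydrodynamics for all dilute power laws]{Fluctuating hydrodynamics of hard spheres at equilibrium: all power laws between the Boltzmann--Grad scaling and finite density}
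\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the fluctuating Stokes--Fourier equations from the deterministic dynamics of hard spheres of diameter $\eps$ and activity $\mu_\eps$ at equilibrium, in dimension $d\ge2$, whenever $\eps^{-(d-1)}\ll\mu_\eps\le\eps^{-\gamma}$ for some $\gamma<d$. The size of the system, counted in mean free paths, may thus be an arbitrarily large power of the inverse volume fraction.
\end{abstract}

\maketitle

Derivations of fluid equations from hard spheres go through the Boltzmann equation, and stop when the errors made at each mean free time add up to order one. We show that at equilibrium these errors add up diffusively. The hydrodynamic limit then survives long after that point.

\section{From particles to fluids}

\subsection{The particle system}
Balls of unit mass and diameter $\eps$ move freely in the unit torus $\T^d$, $d\ge2$, until two of them touch. If $\omega$ is the direction between their centers, their velocities then become
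$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .$$
A configuration is a finite set $Z$ of points $z=(x,v)$. It is \emph{admissible} if the balls do not overlap. The flow $\Phi_t$ is defined for almost every admissible configuration \cite{Al}. It preserves the Gibbs measure, which is the Poisson process of intensity $\mu_\eps\,dx\,\cM(v)dv$ conditioned to be admissible, $\cM$ being the standard Gaussian density. We write $\E$ for the expectation under this measure. The mean free path and the volume fraction are of order
$$\alpha:=(\mu_\eps\eps^{d-1})^{-1},\qquad r:=\mu_\eps\eps^d=\eps/\alpha .$$
With the notation $\Sigma h:=\sum_{z\in Z}h(z)$, the fluctuation field is
$$\zeta^\eps_t(h):=\mu_\eps^{-1/2}\big((\Sigma h)\circ\Phi_t-\E\,\Sigma h\big).$$
When $r\to0$ and $\mu_\eps\to\infty$, the field $\zeta^\eps_0$ converges to the white noise with covariance $\int h_1h_2\,\cM\,dxdv$, see \cite{Sp}.

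\subsection{The kinetic level}
Let $\Delta h$ be the increment of $h(z)+h(z_*)$ in a collision. The linearized collision operator is
$$\cL h(v):=-\int\Delta h\;((v-v_*)\cdot\omega)_+\,\cM(v_*)\,dv_*d\omega .$$
Its kernel in $L^2(\cM dv)$ is spanned by $1,v,|v|^2$. It is invertible on the orthogonal complement, and the inverse preserves polynomial growth \cite{Gr,Ca}. Put $A=v\otimes v-|v|^2\mathrm{Id}/d$, $B=\frac12v(|v|^2-d-2)$, $\tilde A=\cL^{-1}A$ and $\tilde B=\cL^{-1}B$. The transport coefficients are
$$\nu:=\frac1{(d-1)(d+2)}\int A:\tilde A\,\cM dv,\qquad\kappa:=\frac2{d(d+2)}\int B\cdot\tilde B\,\cM dv .$$

\subsection{Fluctuating hydrodynamics}
For smooth $\phi=(\varphi,\psi):\T^d\to\R^d\times\R$ with $\nabla\cdot\varphi=0$, set as in \cite{BGSS3}
\begin{equation}\label{xi}
\xi^\eps_\tau(\phi):=\zeta^\eps_{\tau/\alpha}(h_\phi),\qquad h_\phi:=\varphi\cdot v+\psi\Big(\frac{|v|^2}{d+2}-1\Big).
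\end{equation}
The expected limit is $\cU_\tau(\varphi)+\Theta_\tau(\psi)$, where
\begin{equation}\label{SF}
\partial_\tau\cU=\nu\Delta_x\cU+\sqrt{2\nu}\,P\nabla\cdot\dot{\mathbb W},\qquad
\partial_\tau\Theta=\kappa\Delta_x\Theta+\sqrt{\tfrac{4\kappa}{d+2}}\,\nabla\cdot\dot W .
\end{equation}
Here $P$ is the Leray projection and $\dot{\mathbb W},\dot W$ are independent space-time white noises. We take the stationary solution whose one-time law is centered Gaussian with variance $\int|\varphi|^2+\frac2{d+2}\int\psi^2$.

\begin{Thm}\label{main}
Let $d\ge2$, $\gamma<d$ and $T>0$. Assume that $\eps\to0$ with
$$\mu_\eps\eps^{d-1}\to\infty\qquad\text{and}\qquad\mu_\eps\le\eps^{-\gamma}.$$
Then $(\xi^\eps_\tau)_{\tau\in[0,T]}$ converges in law, in the Skorokhod space of distribution-valued paths, to the stationary solution of \eqref{SF}.
\end{Thm}

Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS3} proved this convergence for $d\ge3$ and $\alpha^{-1}\le\log\log\log\mu_\eps$. Theorem \ref{main} allows $\alpha^{-1}\le\eps^{-a}$ for every $a<1$. The endpoints of the range of exponents are the natural ones: there is no hydrodynamic limit at $\mu_\eps=\eps^{-(d-1)}$, and the gas is no longer dilute at $\mu_\eps=\eps^{-d}$.

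One would like to assume only $\alpha\to0$ and $r\to0$. We do not prove this. Our argument needs the number of particles to be polynomial in $1/r$, so the case $r=1/|\log\eps|$, for instance, remains open.

\section{The fluctuation field on long times: earlier results, and plan of the proof}

\subsection{Earlier results}
Lanford's theorem \cite{La} covers a fraction of a mean free time. At equilibrium, the linearized Boltzmann equation was derived for long times in \cite{BGSR} for $d=2$ and in \cite{BGSS1} for $d\ge3$; see also \cite{LB}. Gaussianity was proved in \cite{BGSS2}. The error bounds in \cite{BGSS1,BGSS2} are negative powers of $\log\log\mu_\eps$, which explains the range in \cite{BGSS3}.

Away from equilibrium, Deng, Hani and Ma \cite{DHM1,DHM2} proved the law of large numbers up to about $(\log|\log\eps|)^{1/2}$ mean free times, and deduced nonlinear fluid equations. The preprint \cite{OA} gives a central limit theorem on fixed kinetic time intervals. In Theorem \ref{main} the number of mean free times is $\alpha^{-2}$, which can be any power of $1/r$.

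For stochastic lattice gases, results of this type follow from a fluctuation--dissipation decomposition of the currents, with a remainder that is small in a resolvent norm \cite{LY,BEM}. We borrow this scheme. The difficulty is that hard spheres provide no Dirichlet form.

\subsection{Units, and a noisy dynamics}
From now on lengths and times are measured in units of $\alpha$. The torus has side $L=1/\alpha$, the balls have diameter $r$, and the intensity is
$$m(dz)=\mu\,dx\,\cM(v)dv,\qquad\mu=r^{1-d}.$$
We write $N=\mu L^d=\mu_\eps$ and $\ell=\log(1/r)$. A quantity is \emph{polynomial} if it is bounded by a fixed power of $1/r$. By assumption $L\to\infty$ and $L$ is polynomial. The time interval is $[0,TL^2]$. Constants $c,C>0$ do not depend on $\eps$.

In the \emph{noisy dynamics}, each particle also receives at rate one a kick $v\mapsto\sqrt{1-\eta^2}\,v+\eta\mathsf g$, with $\mathsf g$ standard Gaussian. Here $\eta=r^{K_0}$, with $K_0$ large depending on $d$ and $\gamma$. Let $Q$ be the transition operator of a kick, so that $0\le Q\le1$ in $L^2(\cM dv)$. The generator is
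$$\cG=\cA+\cS,\qquad\cS=\sum_i(Q_i-1),$$
where $\cA$ generates $\Phi_t$. The Gibbs measure is invariant, and $\cS$ is bounded and symmetric. We put $\cE(F)=-\la F,\cS F\ra$. We denote by $M_t(F)$ the compensated sum of the jumps of $F$ at the kicks.

One geometric fact will be used repeatedly. Call a law on $\R^d$ \emph{spread} if it gives mass at most $\ell^C|E|^c$ to every set $E$. Given one of the four velocities of a collision, of size at most $\ell^2$, each of the other three is spread. Indeed $v'-v$ and $v_*'-v$ have densities bounded by $\ell^C|y|^{1-d}$ and $\ell^C|y|^{-1}$. Now emit a particle from a given point with a spread velocity. Consider a path of speed at most $\ell^2$, which is at distance at least $\varrho\le1$ from that point at the time of emission. An encounter takes time at least $\varrho/\ell^C$, so
\begin{equation}\label{hit}
\mathbb P(\text{the particle comes within $\varrho'$ of a given straight piece of the path})\le\ell^C(\varrho'/\varrho)^c
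\end{equation}
on time intervals of length at most $\ell^2$.

\subsection{Plan of the proof}
In Section \ref{s:shadow} we show that the noise does not change the law of the fluctuation field. In Section \ref{s:corr} we write the currents of the noisy system as a gradient, a time derivative, a martingale and a remainder. The remainder has size $\exp(-c\ell^{0.99})$, which is far too large to be integrated in absolute value up to time $L^2$.

The main step is the resolvent estimate of Section \ref{s:res}. It says that the time integral of such a remainder grows diffusively, with a loss $\exp(C\ell^{0.98})$ only.

Both steps rest on the following mechanism. A particle which collides $K$ times in a row amplifies a kick by about $r^{-K}$. For a large fixed $K$, such chains are frequent enough to act as a macroscopic noise on all other particles. Sections \ref{s:tame} and \ref{s:chain} contain the tools, and Section \ref{s:end} concludes.

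\section{Comparison with the noisy dynamics}\label{s:shadow}

Shadowing is a classical route to stochastic stability \cite{Ki}. Since polynomial losses are harmless here, convexity of the balls is enough and no hyperbolicity is needed.

\begin{Prop}\label{shadow}
If $K_0$ is large, the stationary deterministic and noisy processes can be coupled so that, with probability tending to one, they have the same number of particles and are within distance $\sqrt\eta$ at all integer times $t\le TL^2$.
\end{Prop}

\begin{proof}
Write $P$ for polynomial bounds which do not depend on $K_0$. Sample a deterministic trajectory and, independently, a noise. With high probability the number of particles, the energy, the number of kicks and their Gaussian vectors are at most $P$.

Cut the time interval at the kick times and at the multiples of a step $h$, with $1/h$ an integer. Call these times $t_0<\dots<t_M$. At a given time, the probability that two different pairs are within distance $r+Ph$ is at most $Ph^2$. We can therefore fix $h=1/P$ so that, with high probability, at most one pair can touch during each step. By a second union bound we may assume that this pair is at distance at least $r+1/P$ at both ends of the step, has relative speed at least $1/P$, and has an impact parameter at distance at least $1/P$ from $r$. Call such data regular. For regular data, each map $\Phi_{t_{j+1}-t_j}$ has $C^2$ norm at most $P$ on a ball of radius $1/P$.

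For sequences $\mathbf Z=(Z_j)_{j\le M}$, $Z_j=(X_j,V_j)$, near the trajectory, define
$$\mathcal F_\eta(\mathbf Z)=\big(X_0,\ (Z_{j+1}-\mathsf k_j^\eta\,\Phi_{t_{j+1}-t_j}Z_j)_{j<M},\ X_M\big),$$
where $\mathsf k_j^\eta$ is the kick at time $t_{j+1}$, if there is one. We claim that $\|(d\mathcal F_0)^{-1}\|\le P$.

Across a collision a variation transforms as
$$\delta X^+=\mathsf R\,\delta X^-,\qquad\delta V^+=\mathsf R(\delta V^-+\mathsf C\,\delta X^-),\qquad\mathsf C=2|V\cdot\mathbf n|\,\mathsf p^T\mathrm{I\!I}\,\mathsf p,$$
see \cite{SC}. Here $\mathsf R$ is the reflection in the wall of the configuration space, $\mathbf n$ is its normal, $\mathrm{I\!I}\ge0$ is its second fundamental form, and $\mathsf p$ is the projection onto the wall along $V^-$. After undoing the reflections, inverting $d\mathcal F_0$ amounts to solving $\ddot y=\sum_c\delta_{t_c}\mathsf C_c\,y$ with prescribed end values and prescribed jumps of $y,\dot y$ at the $t_j$. Subtract a piecewise affine function to remove the end values and the jumps of $y$. The form $\int|\dot y|^2+\sum_c\mathsf C_c\,y(t_c)\cdot y(t_c)$ then dominates $\sup|y|^2/P$. This bounds $y$, then $\dot y$, and proves the claim.

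The inverse function theorem gives $\mathbf Z^\eta$ with $\mathcal F_\eta(\mathbf Z^\eta)=\mathcal F_0(\mathbf Z)$ and $|\mathbf Z^\eta-\mathbf Z|\le P\eta$. This is a noisy trajectory. The map $Z_0\mapsto Z_0^\eta$ is injective on regular data, by local uniqueness for $\mathcal F_0$. Since $|\det d\mathcal F_\eta|=|\det\partial(X_0,X_M)/\partial Z_0|$, its Jacobian is
$$|\det d\mathcal F_0(\mathbf Z)|\,/\,|\det d\mathcal F_\eta(\mathbf Z^\eta)|=1+O(P\eta).$$
The Gibbs density also changes by a factor $1+O(P\eta)$. The joint law of $Z_0^\eta$ and the noise is therefore within $o(1)$ of the product law in total variation.
\end{proof}

\section{Observables on short time intervals}\label{s:tame}

Let $\delta\simeq\exp(-\ell^{0.98})$, with $L/\delta$ an integer. In this section and in Section \ref{s:res} we measure lengths and times in units of $\delta$. We keep the letters $r,\mu,L$, which change by factors $r^{o(1)}$, and we keep the value of $\ell$. Thus $\mu r^{d-1}=\delta$. Set
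$$n_0=\ell^{0.15},\qquad\Lambda=e^{\sqrt\ell},\qquad\theta=\delta^{\epsilon},\qquad\rho=r\theta^{-1},\qquad\rho_1=r\theta^{-3}.$$
The constant $\epsilon>0$ is so small that the factors $\theta^{-C}$ below are at most $\delta^{-0.01}$. All times satisfy $|t|\le\theta^{-3}$.

A quantity is \emph{negligible} if it is $O(\exp(-c\ell^{1.1}))$. A property is \emph{typical} if it fails with negligible probability. We write $a\lesssim b$ if $a\le\Lambda^Cb$ up to a negligible term.

\subsection{Adding particles}
A \emph{kernel} of order $k$ is a function $g(A;Y)$ of a list $A$ of $k$ points and of a configuration $Y$, which vanishes unless $Y+A$ is admissible. Its norm is given by $\|g\|^2=\int\E\,g^2\,dm^{\otimes k}$. A \emph{field} is a kernel of order one. By definition of the Gibbs measure, a field satisfies
$$\E\sum_{z\in Z}u(z;Z-z)=\int\E\,u(z;Y)\,dm(z),$$
and similarly at higher order. In particular the correlation functions with respect to $m$ are at most $1$. On admissible $k$-tuples they are at least $1-Ck\mu r^d$.

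For admissible $Y+A$ put $D_AF(Y)=\sum_{S\subset A}(-1)^{|A\setminus S|}F(Y+S)$. This defines a kernel $D^kF$ of order $k$, and $D^*$ denotes the adjoint map, at any order. Define the observable $[g]$ by
$$\la[g],F\ra=\int\E\big[g(A;Y)\,(F(Y+A)-F(Y))\big]\,dm^{\otimes k}(A).$$
Since $F(Y+A)=\sum_{S\subset A}D_SF(Y)$, we have
\begin{equation}\label{marg}
[g]=\sum_{S\ne\emptyset}D^*g_S,
\end{equation}
where $g_S$ is obtained by integrating out the variables not in $S$.

For a field $u$, expanding the square gives
$$\|D^*u\|^2=\|u\|^2+\iint\E\big[(u(y;Y+z)-u(y;Y))(u(z;Y+y)-u(z;Y))\big]dm(y)dm(z).$$
Overlapping pairs $y,z$ contribute at most $C\mu r^d\|u\|^2$ in absolute value. The other pairs contribute at most $\|Du\|^2$, and their contribution is nonnegative if $u=DF$. Hence
\begin{equation}\label{poinc}
\|D^*u\|\le2\|u\|+\|Du\|,\qquad\Var F\le2\|DF\|^2 .
\end{equation}
This is the Bochner argument of \cite{KL,BCDP}. It holds in any region, with any boundary condition.

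\subsection{Clusters}
Two particles are \emph{linked} if they come within distance $\rho_1$ during the time interval considered. \emph{Clusters} are the connected components.

Fix at most $Cn_0$ particles or prescribed paths, with speeds at most $\ell^2$. We have the following \emph{tree bound} for $k\le Cn_0$:
\begin{equation}\label{tree}
m^{\otimes k}\{k\text{ further particles, all connected to the fixed objects}\}\le\delta^{0.9k}.
\end{equation}
To see this, argue as in \cite{BGSS1}. Fix the velocities and the order in which groups merge. Until it merges, a group without fixed objects can be translated rigidly. The merger confines this translation to a tube of radius $\rho_1$. There are $k$ such mergers, and each costs $\ell^C\mu\rho_1^{d-1}\theta^{-3}$ after integration in the velocities.

The following properties are therefore typical, simultaneously for all $|t|\le\theta^{-3}$:
\begin{itemize}
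\item[(a)] all clusters have at most $n_0$ particles, and all speeds are at most $\ell$;
\item[(b)] every ball of radius $s\ge r$ contains at most $\ell^2(1+\mu s^d)$ particles.
\end{itemize}
For (a), apply \eqref{tree} to the first group whose size lies in $(n_0,2n_0]$, and use conservation of energy with initial speeds at most $\ell^{0.6}$. For (b), use a union bound on a fine space-time grid.

By \cite{BFK}, $k$ equal balls in $\R^d$ have at most $(Ck)^{Ck^2}$ collisions. A cluster of $Cn_0$ particles thus has at most $\Lambda$ collisions.

Property (b) implies \emph{finite speed of propagation}: the region where two typical configurations differ grows at speed at most $\ell^4$. Indeed, during a time $r/\ell$ a discrepancy can only pass between particles initially within $3r$ of each other. By (b), a chain of such particles in the union of the two configurations has diameter at most $C\ell^2r$.

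\subsection{Tame observables}
Let $dA$ be the measure $\sum_km^{\otimes k}/k!$ on admissible finite sets. Every observable can be written $F(Z)=\sum_{A\subset Z}D_AF(\emptyset)$, and we put
$$|F|_\beta=\int|D_AF(\emptyset)|\,\exp\Big(\beta\sum_{z\in A}(1+|v|^2)\Big)\,dA .$$
For a kernel we also integrate over its variables, with the same weight. We say that $F$ has \emph{level} $j$ if
$$|F|_{\ell^{-j}}+\|F\|_{L^p}\le\exp(j\ell^{1.01}),\qquad p=\ell^4 .$$
It is \emph{tame} if it has a level $j\in[10,\ell^{0.04}]$. The restriction of a tame function to an atypical event is negligible in $L^2$.

\begin{Lem}\label{stab}
Each of the following operations on observables and kernels of bounded order raises the level by at most a constant:
\begin{itemize}
\item[(i)] linear combination with polynomial total weight; multiplication by a polynomially bounded function of $A$; integration of a variable, or its summation over the particles of $Y$; insertion of a particle into $Y$;
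\item[(ii)] transport by the flow, the variables of a kernel being followed as marked particles; multiplication by the indicator that the flow of $Y$ stays at a distance $\varrho\le\rho_1$ from at most $Cn_0$ prescribed paths of speed at most $\ell^2$;
\item[(iii)] multiplication by a polynomially bounded function of the cluster of a marked particle, which vanishes on clusters violating {\rm(a)}.
\end{itemize}
\end{Lem}

\begin{proof}
The number of particles is at most polynomial because of the exclusion. This gives the $L^p$ bounds. The bounds on $|\cdot|_\beta$ in (i) follow from the definition and from
\begin{equation}\label{cauchy}
|D^kF|_{\beta/2}\le(Ck/\beta)^k|F|_\beta .
\end{equation}

By duality, (ii) is Lanford's estimate \cite{La,GST} for the BBGKY hierarchy, here for the system killed on the tubes around the paths. Start from data bounded by $\cM^{\otimes k}e^{\beta(k+|V|^2)/2}$. The $k$-particle flows preserve such bounds. Adding a particle on the surface of a ball or of a tube multiplies them by at most $C\delta(k+|V|^2)+\ell^C\mu\rho_1^{d-1}$. In the $i$-th Duhamel iterate, give up $\beta/2i$ in the exponent at each addition. This iterate is then at most $(C\delta^{0.9}/\beta)^i\cM^{\otimes k}e^{\beta(k+|V|^2)}$, and the series converges.

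For (iii), sum over the set $A\subset Y$ of the other members of the cluster. The requirement that $Y-A$ avoid the cluster is of type (ii). Expand the function as $\sum_{S\subset A}D_S$, integrate $A\setminus S$ by \eqref{tree}, and use \eqref{cauchy} with $k\le n_0$.
\end{proof}

\begin{Lem}\label{bern}
For tame observables or kernels, $\|D^kF\|\lesssim\|F\|$ if $k\le Cn_0$, and $\|D^*g\|\lesssim\|g\|$. Let moreover $F_x$ be tame observables indexed by lattice points. Assume that the conditional mean of $F_x$, given the configuration outside the box of side $R$ centered at $x$, is negligible. Then
\begin{equation}\label{orth}
\Big\|\sum_xF_x\Big\|^2\lesssim R^d\sum_x\|F_x\|^2 .
\end{equation}
\end{Lem}

\begin{proof}
Let $a_k=\|D^kF\|$ and $\beta=\ell^{-j}$. Interpolation between $L^1$ and $L^p$ gives $a_k\le(Ck/\beta)^k\exp(\ell^{1.05})$. By \eqref{poinc}, $a_{k+1}^2\le a_k(2a_{k+1}+a_{k+2})$. The ratio $a_{k+1}/a_k$ therefore decreases by at most $2$ at each step. If it exceeds $\ell^5/\beta^2$ for some $k\le\ell$, comparison with the bound on $a_{\lfloor\ell^2\rfloor}$ shows that $a_{k+1}$ is negligible. Since $(\ell^5/\beta^2)^{Cn_0}\le\Lambda$, the first claim follows.

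For the second claim write $\|D^*g\|^2=\la g,D^kD^*g\ra$. For \eqref{orth} put $F=\sum F_x$. The Poincar\'e inequality in each box gives
$$\|F\|^2=\sum_x\la F_x,F\ra\lesssim\Big(R^d\sum_x\|F_x\|^2\Big)^{1/2}\|DF\| .\qedhere$$
\end{proof}

Let $w\ge0$ be supported on sets of at most $Cn_0$ particles, and put $w^*(S)=\int w(S+A)\,dA$. Expanding in the $D_SF$ and using Lemma \ref{bern}, we get for tame $F$
\begin{equation}\label{insert}
\begin{aligned}
\int\E|F(Y+A)-F(Y)|^2\,w(A)\,dA&\lesssim\sup_{S\ne\emptyset}w^*(S)\,\|F\|^2,\\
\int\E|F(Y+A)|^2\,w(A)\,dA&\lesssim\sup_Sw^*(S)\,\|F\|^2 .
\end{aligned}
\end{equation}

This reduces questions about the gas to questions about a few particles in vacuum. A \emph{probe} is a random family of boundedly many paths, or of particles inserted at given times, independent of the gas.

\begin{Lem}\label{vac}
Consider an event which depends only on a probe and on the set $A$ of particles connected to it. Assume that its probability is at most $p_0$ for every fixed $A$ of size at most $Cn_0$, with speeds at most $\ell$, evolving in vacuum. Then
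$$\E\big[|F|^2\one_{\rm event}\big]\lesssim(p_0+\delta^{0.9})\|F\|^2$$
for tame $F$, possibly with Hilbert space values. The probe may also be chosen as a function of the cluster of a marked particle.
\end{Lem}

\begin{proof}
Apply \eqref{insert}, with $w(A)$ the probability that $A$ is connected to the probe and that the event occurs. In $w^*(S)$ the term without integration is at most $p_0$, and the others are bounded by \eqref{tree}. If the probe depends on a cluster, integrate first over the particles outside that cluster, then over those inside.
\end{proof}

Finally let $\mathfrak s(dc)=\frac12\mu^2r^{d-1}((v-v_*)\cdot\omega)_+\cM(v)\cM(v_*)\,dx\,dv\,dv_*\,d\omega$ be the flux of colliding pairs $c$.

\begin{Lem}\label{trace}
Let $g(c;Y)$ be a kernel on colliding pairs, tame with respect to $\mathfrak s$. Let $0\le\chi\le1$ be supported in an interval $I\subset[0,1]$. Up to a term negligible in $L^1$, the observable
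$$\sum_{\text{\rm collisions }c}\chi(t_c)\,g(c;\Phi_{t_c}Z-c)-\int\chi(t)\int g(c;\Phi_tZ)\,\mathfrak s(dc)\,dt$$
equals a tame observable $X$ with $\|X\|^2\lesssim|I|\int\E g^2\,d\mathfrak s$.
\end{Lem}

\begin{proof}
Define $X$ by omitting the collisions whose cluster violates (a). It is tame by the proof of Lemma \ref{stab}(iii). Put $X_t=X\circ\Phi_{-t}$. Up to a negligible term,
$$\|X\|^2=\int\chi(t)\int\E\big[g(c;Y)(X_t(Y+c)-X_t(Y))\big]\mathfrak s(dc)\,dt,$$
with the same restriction on clusters. Write $Y=Y'+A$, where $A+c$ is the cluster of $c$, and subtract $X_t(Y')$ from both terms.

The first difference is $X(Y_0'+\Gamma)-X(Y'_0)$, where $Y'_0$ and $\Gamma$ are the states of $Y'$ and $A+c$ at time $0$. The measure $dt\,\mathfrak s(dc)\,dA$ is carried to at most $\Lambda\,d\Gamma$. The second difference is $X_t(Y'+A)-X_t(Y')$. By \eqref{insert} and \eqref{tree}, both have square integral $\lesssim\|X\|^2$. Conclude by Cauchy--Schwarz.
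\end{proof}

\section{Chains of collisions}\label{s:chain}

Fix $K_1$ such that $\eta^{-d}\mu^{-K_1}\le r^2$ in both systems of units, and let $K=2K_1+3$.

In a \emph{chain}, a particle called the \emph{bullet} leaves a given point at time $0$ with velocity $p_0$. It collides with $K$ \emph{scatterers} at times $0.1<t_1<\dots<t_K<0.3$. The $j$-th collision has normal $\omega_j$. It changes the velocity of the bullet from $p_{j-1}$ to $p_j$, and that of the scatterer from its \emph{inner} velocity $w_j$ to its \emph{outer} velocity $w_j'$.

Given $p_{j-1}$ and $w_j$, the velocity $p_j$ ranges over a sphere. Given $p_{j-1}$ and $w'_j$, it ranges over a hyperplane. We ask that $p_j-w_{j+1}$ be transversal to this sphere and $p_j-w_{j+1}'$ to this hyperplane. For $j=0$ we ask both vectors to be transversal to $e^\perp$, where $e$ is a given unit vector. We also ask that no collision be grazing or head-on.

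These conditions hold for generic parameters $(t_j,\omega_j,w_j-p_0)$. We draw the parameters uniformly from a small closed ball on which they hold, rotated according to $e$. A \emph{past chain} is the time reverse of a chain.

A \emph{relay} attached to a \emph{target} $w=(x,v)$, $|v|\le\ell$, is the following random trajectory on $[0,1]$, in the units of Section \ref{s:tame}. Choose uniformly
$$t\in[0.4,0.6],\qquad\omega\in\{|v\cdot\omega|\le1\},\qquad s\in[1,2],\qquad\zeta\in\omega^\perp\text{ with }|\zeta|\le1 .$$
At time $t$ a bullet with velocity $\zeta+(v\cdot\omega-s)\omega$ hits the target from the direction $\omega$. The target leaves with velocity $v-s\omega$. The bullet arrives through a past chain and leaves through a chain, both with $e=\omega$. The $2K+1$ auxiliary particles have bounded velocities, and $\cM(v-s\omega)$ is comparable to $\cM(v)$.

\begin{Lem}\label{chain}
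{\rm(i)} At a time in $[-1,-0.4]$, fix the position of the bullet and the states of the $K$ scatterers. The velocities of the bullet which produce a past chain with $|p_0|\le C$ have measure at most $Cr^{K(d-1)}$. This holds in both systems of units.

{\rm(ii)} Given $w$, the initial states of the auxiliary particles of a relay have density at most $\delta^{-C}$ with respect to $m^{\otimes(2K+1)}$. Given $(w,t,\omega,s)$, any nonempty subset $S$ of them has density at most $r^{-o(1)}/\mu$ with respect to $m^{\otimes S}$, unless $S$ contains the bullet and more than $K_1$ scatterers of the past chain. The symmetric statement holds for the final states.

{\rm(iii)} Consider a path with at most $\Lambda$ straight pieces and speed at most $\ell^2$. Assume that it avoids the line of $w$, and is at distance at least $\varrho$ from it during $[0.4,0.6]$. The probability that the relay touches this path, or has an unprescribed collision, is $\lesssim(r/\varrho)^c+r^c$.
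\end{Lem}

\begin{proof}
We compute Jacobians at $r=0$. All maps are smooth in $r$ and in parameters which range over compact sets, so the bounds persist for small $r$.

Use as coordinates the velocities $\tilde w_j$, either all inner or all outer. If $y_j$ is the $j$-th collision point, the line of scatterer $j+1$ is at time $0$ at the point
$$y_j+(t_{j+1}-t_j)p_j-t_{j+1}\tilde w_{j+1}.$$
By transversality this is a local diffeomorphism in $(p_j,t_{j+1})$, and it does not depend on later parameters. The Jacobian matrix is block triangular. So if $p_0$ has a bounded density on a hyperplane orthogonal to $e$, the $K$ lines have a bounded joint Lebesgue density.

The same argument applies to a past chain read forward in time, with the initial position of the bullet fixed and its velocity free. The transversality conditions are those already imposed on the spheres. Lebesgue measure on the scatterers is at most $Cr^{K(d-1)}$ times Lebesgue measure on the collision parameters. This gives (i).

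An incoming particle whose collision parameters have a bounded density has density at most $C/\delta$ with respect to $m$. Applying this at each collision gives the first claim of (ii). It also shows that, given the central collision, any set of scatterers of the future chain has density at most $\delta^{-C}$ at time $0$.

Suppose that $S$ does not contain the bullet. Use $\zeta$ and the triangular argument for the past chain if $S$ meets it, and for the future chain otherwise. This gains a factor $1/\mu$.

Suppose that $S$ contains the bullet and at most $K_1$ scatterers of the past chain. Then $S$ misses two consecutive ones. Let $S_1$ consist of the bullet and of the members of $S$ hit before these two. Let $b$ be the line of the bullet just after them. Integrate over $b$ with respect to $m$ and read the chain forward in time. The first missing collision gives the bullet a velocity with bounded density. The second collision point, and then the line $b$, therefore have bounded Lebesgue densities. Hence $(b,S_1)$ has density at most $\delta^{-C}/\mu$ with respect to $m\otimes m^{\otimes S_1}$. This is the conditional density of $S_1$ given the later part of the relay. The remaining members of $S$ are covered by the previous case.

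For (iii), every straight piece is emitted from a collision point with a spread velocity. Each collision point other than the central one ends a flight with spread velocity and duration bounded below. It is thus at distance at least $\sqrt r$ from any given path, except with probability $\lesssim r^c$. Apply \eqref{hit}. Unprescribed collisions are treated in the same way, generating the pieces from the center outward.
\end{proof}

\section{Decomposition of the collision term}\label{s:corr}

In this section the unit of length is the mean free path, and $n=\lfloor\ell^{0.99}\rfloor$. Note that $\ell^{Cn}=r^{-o(1)}$.

Let $\sigma$ be a function of a colliding pair which is bounded by a fixed polynomial in the velocities and vanishes for speeds above $\ell$. It is supported either in a ball of radius one or in the whole torus. Accordingly, put $N_\sigma=\mu$ or $N_\sigma=N$. Set
$$\bar\sigma(z)=\int\sigma\big(z,(x+r\omega,v_*)\big)\,((v-v_*)\cdot\omega)_+\cM(v_*)\,dv_*d\omega .$$

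\begin{Prop}\label{corr}
There are observables $G,G',R$ and a constant $c_\sigma$, linear in $\sigma$ and covariant under the isometries of the torus, with the following properties. Along the noisy dynamics, for each $t\le TL^2$ and up to a term negligible in $L^1$,
\begin{equation}\label{FD}
\sum_{t_c\le t}\sigma(c)+(G+G')\Big|_0^t=\int_0^t\big(\Sigma\bar\sigma+c_\sigma+R+\cS G'\big)ds+M_t(G+G').
\end{equation}
Moreover $\E R=0$ and
$$\|DG\|^2\le CN_\sigma,\qquad\|DG'\|^2\le r^cN_\sigma,\qquad\|R\|^2\le e^{-cn}N_\sigma .$$
The observable $R$ has bounded level. Up to a negligible term it depends only on the particles within distance $\ell^6$ of the support of $\sigma$.
\end{Prop}

We expand in centered multiple sums. These are dual to the correlation errors of \cite{PS,DHM1}:
$$I_k(\Psi)=\sum_{S\subset\{1,\dots,k\}}(-1)^{k-|S|}\sum_{\text{distinct }(z_i)_{i\in S}\text{ in }Z}\ \int\Psi\prod_{i\notin S}dm(z_i).$$
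The variables in $S$ are called real, and the others virtual.

\subsection{Tree polynomials}
A \emph{tree polynomial} is an observable $F=\sum_{A\subset Z}a(A)$ of degree at most $Cn$ with the following property. If a nonempty subset of the variables of $|a|$ is fixed and the others are integrated, the result is at most $r^{-o(1)}$. Its \emph{mass} is $\|a\|_1$.

Expand a power of $F$ according to the coincidences between particles, and integrate one factor at a time. This gives
\begin{equation}\label{mom}
\|F\|_{L^p}\le r^{-o(1)}(1+\|a\|_1),\qquad\int\E|D_zF|^q\,dm(z)\le r^{-o(1)}\|a\|_1\quad(q=2,4).
\end{equation}
So a tree polynomial with polynomial mass and speeds at most $\ell^2$ has bounded level.

If $\Psi$ is symmetric, has the above property, and vanishes on non-admissible sets, then
\begin{equation}\label{iso}
\Big\|\frac1{k!}DI_k(\Psi)\Big\|^2\le\frac k{k!}\|\Psi\|_2^2+r^{1-o(1)}\|\Psi\|_1 .
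\end{equation}
Indeed the first term is the exact value for the Poisson process. The Gibbs correlation functions are $1-O(kr)$ on admissible sets. An overlap between two real variables confines one of them to a set of $m$-measure $O(r)$. The same comparison shows that different orders $k$ are orthogonal, up to the same error.

\subsection{Proof of Proposition \ref{corr}}\mbox{}

\smallskip\noindent{\bf Step 1. The kernels.}
Let $\bar\nu(v)\ge c$ be the collision frequency. Put $\gamma_k=0$ for $k\le n$ and $\gamma_k=e^{c_0n}$ for $n<k\le2n$, with $c_0$ small. Starting from an admissible $k$-tuple, let the particles move freely, with kicks, until the first contact, at time $t_*$. Define
$$\Psi_k=\E\Big[\exp\Big(-\int_0^{t_*}\Big(\gamma_k+\sum_i\bar\nu(v_i)\Big)dt\Big)\,\sigma_k\Big],\qquad\sigma_2=\sigma,\qquad\sigma_{k+1}=\Delta\Psi_k .$$
Here $\Delta\Psi_k=\Psi_k(z',\cdot)+\Psi_k(z_*',\cdot)-\Psi_k(z,\cdot)-\Psi_k(z_*,\cdot)$, where $(z,z_*)$ is the pair in contact. Set $\Psi_k=0$ on non-admissible tuples, and
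$$G=\sum_{k=2}^{2n}\frac1{k!}I_k(\Psi_k).$$

We have $|\Psi_k|\le4^k\ell^C$. Reversing time gives a branching process. It starts from a colliding pair. Its particles move backward and receive kicks. At rate $\bar\nu$ each of them acquires a new partner in contact, with or without scattering according to a fair coin. The measure $|\Psi_k|\,dm^{\otimes k}/k!$ is at most $C2^kN_\sigma$ times the occupation measure of this process.

Histories with a speed above $\ell^2$, a duration above $\ell^2$, more than $\ell^4$ kicks, or a Gaussian vector above $\ell$ have negligible mass. We discard them from all kernels once the identity in Step 4 has been written. Between two branchings, each particle then stays within distance $r$ of a straight line. The argument for \eqref{tree}, at fixed noise, shows that $I_k(\Psi_k)$ is a tree polynomial.

\smallskip\noindent{\bf Step 2. Two geometric estimates.}
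After a branching, both velocities and their difference are spread. For a given pair of particles, condition at the last branching of either one. This shows that the expected time during which two particles are within distance $2\sqrt r$ is $O(r^c)$. So, except with probability $O(r^c)$, every branching occurs at distance at least $\sqrt r$ from the other particles. By \eqref{hit}, contacts other than the branchings themselves have probability $O(r^c)$.

Write $\bar\nu(v_i)-\mathsf K_i$ for the linearized collision operator in the variable $z_i$, with the partner placed at $x_i+r\omega$. Let $|\mathsf K_i|$ be the operator in which the three terms of $\mathsf K_i$ are counted positively. If $x_i$ is at distance at least $\sqrt r$ from the other particles, then
\begin{equation}\label{gain}
|\mathsf K_i|\,|\Psi_k|\le r^c .
\end{equation}
Indeed, fix the noise. Until the first contact of particle $i$, the others follow one of at most $4^k$ histories, which do not depend on $z_i$. Particle $i$ must hit one of these paths, and its velocity under $|\mathsf K_i|$ is spread. So \eqref{hit} applies.

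The remaining part of $|\mathsf K_i||\Psi_k|$ has mass $O(r^cN_\sigma)$ by the first estimate. It follows that
\begin{equation}\label{cross}
\int|\Psi_k|\;|\mathsf K_i||\Psi_k|\,dm^{\otimes k}\le r^cN_\sigma .
\end{equation}

\smallskip\noindent{\bf Step 3. The noise stops the expansion.}
We claim that
\begin{equation}\label{decay}
\frac1{k!}\|\Psi_k\|_2^2\le(Ce^{-ck}+r^c)N_\sigma ,
\end{equation}
with $c$ independent of $c_0$.

Let $\mathcal C_i$ be the set of tuples in which particle $i$ is the bullet of a past chain, as in Lemma \ref{chain}(i), with $K$ of the other particles. The kernel of $Q$ is at most $\eta^{-d}$, so $Q_i\one_{\mathcal C_i}\le r$. Thus $U_k=\Psi_k^2$ satisfies
$$2\Psi_k(Q_i-1)\Psi_k\le(Q_i\Psi_k)^2-U_k\le Q_i(\one_{\mathcal C_i^c}U_k)-U_k+r^{1-o(1)}Q_i|\Psi_k| .$$
On the incoming boundary, $U_{k+1}$ is the sum of four values of $U_k$ and of cross terms. The cross terms have total flux $O(r^cN_\sigma)$, by \eqref{cross} and its time reverse.

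Therefore $U_k\,dm^{\otimes k}/k!$ is bounded, up to mass $O(r^cN_\sigma)$, by $CN_\sigma$ times the occupation measure of a second branching process. This one branches at rate $2\bar\nu$ and carries no weight. It is killed as a whole when a particle $i$ receives a kick in $\mathcal C_i$. It remains to show that it reaches $k$ particles with probability at most $Ce^{-ck}$.

Let $k'=\lfloor c_1k\rfloor$. The velocities of the new particles have uniform Gaussian tails. Except with probability $Ce^{-k'}$, the energy after $j$ branchings is therefore at most $Cj$ for all $k'\le j\le k$. When there are $k'$ particles, half of them then have bounded speed. Each of these, independently and with probability bounded below, produces a past chain followed by a kick within one unit of time. So the process survives this unit of time with probability at most $e^{-ck'}$.

On the other hand, the total branching rate with $j$ particles is at most $Cj$. If $c_1$ is small, the probability of going from $k'$ to $k$ particles in one unit of time is at most $e^{-ck}$. This proves \eqref{decay}. With \eqref{iso} it gives $\|DG\|^2\le CN_\sigma$.

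\smallskip\noindent{\bf Step 4. The drift of $G$.}
Transport and kicks act on real and virtual variables alike, because they preserve $m$. In the interior of the admissible set they turn $\Psi_k$ into $(\gamma_k+\sum\bar\nu(v_i))\Psi_k$. At contacts between two variables they give the outgoing trace of $\Psi_k$ minus its incoming trace $\sigma_k$. Traces are integrated against the flux. When both variables are real, this means a sum over actual collisions.

There remain the collisions of a real variable with a particle outside the tuple. Write each of the two colliding particles as (real $-$ virtual) $+$ virtual. The term with two virtual particles vanishes, by invariance of the Maxwellian. The mixed terms give $\frac1{k!}I_k(\sum_i(\mathsf K_i-\bar\nu(v_i))\Psi_k)$. The last term is $\frac1{(k+1)!}I_{k+1}$ of the incoming trace $\Delta\Psi_k$, and on admissible tuples it cancels the incoming trace of $\Psi_{k+1}$.

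The incoming trace of $\Psi_2$ gives $-\sum_c\sigma(c)+\Sigma\bar\sigma$, plus a constant. What is left of the drift is
\begin{equation}\label{left}
\sum_{k=2}^{2n}\frac1{k!}I_k\Big(\gamma_k\Psi_k+\sum_i\mathsf K_i\Psi_k\Big)+\sum_{k=2}^{2n+1}\frac1{k!}I_k(\mathfrak d_k).
\end{equation}
The surface kernel $\mathfrak d_k$ consists of the outgoing trace of $\Psi_k$ and of the non-admissible part of $\Delta\Psi_{k-1}$. For $k=2n+1$ it is all of $\Delta\Psi_{2n}$.

The first sum in \eqref{left} has variance at most $e^{-cn}N_\sigma$. For $\gamma_k\Psi_k$ use \eqref{iso} and \eqref{decay}, with $c_0$ small. For $\mathsf K_i\Psi_k$ use \eqref{iso} where \eqref{gain} holds, and \eqref{mom} elsewhere.

Each $\mathfrak d_k$ has mass $O(r^cN_\sigma)$. For $k\le2n$ this is Step 2. For $k=2n+1$ it holds because the damping costs a factor $\ell^Ce^{-c_0n}$ at each of $n$ levels. The terms in which a variable in contact is virtual are tree polynomials, so their variance is $O(r^cN_\sigma)$ by \eqref{mom}.

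The other terms form a sum $\sum_cg(c;Z-c)$ over actual collisions. As in \eqref{mom}, $g$ is tame and $\int\E g^2d\mathfrak s\le r^cN_\sigma$. The compensator $\int g\,d\mathfrak s$ is again a tree polynomial of mass $O(r^cN_\sigma)$. Let $G'$ and $X$ be the compensated sums along the deterministic flow on $[0,\delta]$, with weights $1-t/\delta$ and $1/\delta$ respectively. Between kicks, $dG'$ equals $X\,dt$ minus the increment of the compensated sum. By Lemmas \ref{trace} and \ref{bern}, we may replace $G'$ and $X$ by tame observables with $\|DG'\|^2+\|X\|^2\le r^cN_\sigma$.

We let $R$ be the centered sum of $X$ and of the tree polynomials above. This gives \eqref{FD}. Locality follows from the truncations in Step 1 and from finite speed of propagation. \qed

\section{The resolvent estimate}\label{s:res}

The next statement is in mean free path units. We write $\tau_x$ for translations.

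\begin{Prop}\label{res}
Let $R_0$ have bounded level and, up to a negligible term, depend only on the particles within distance $2\ell^6$ of the origin. Assume that $R_0$ is odd under a reflection symmetry of the cube, and uncorrelated with the total momentum. Let $R=\int w(x/L)\,\tau_xR_0\,dx$ with $w\in C^\infty(\T^d)$. Then, for $L^{-2}\le\lambda\le1$ and up to a negligible term,
$$\la R,(\lambda-\cG)^{-1}R\ra\le\delta^{-C}L^d\|R_0\|^2 .$$
\end{Prop}

If $L\le\ell^8$, the bound $\|R\|^2/\lambda$ suffices, so we assume $L>\ell^8$. Put $f=(\lambda-\cG)^{-1}R$ and
$$\mathsf v^2=\la R,f\ra=\lambda\|f\|^2+\cE(f),\qquad\mathsf c=\mathsf v+\|R\| .$$
We now pass to the units of Section \ref{s:tame} and rename $\delta\lambda$ as $\lambda$. We still have $\lambda\ge L^{-2}$ and $\lambda\|f\|^2\le\mathsf c^2$.

We shall use only two further properties of $f$. For tame $G$, $|t|\le\theta^{-3}$, and any field $g$,
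\begin{equation}\label{cost}
|\la G-G\circ\Phi_t,f\ra|\lesssim\theta^{-3}\mathsf c\,\|G\|,\qquad|\la D^*((1-Q)g),f\ra|\le\mathsf c\,\|g\| .
\end{equation}
The first follows from the equation for $\cA f$, the bound $\cE(G)\le\|DG\|^2$, and Lemma \ref{bern}. The second follows from $\|(1-Q)Df\|^2\le\cE(f)$. Throughout this section, negligible errors in pairings with $f$ are understood to be multiplied by $\mathsf c$.

\subsection{Conservation laws}
Let $\Pi_0$ be the projection of $L^2(\cM dv)$ on constants, $\Pi_1$ the projection on the span of $v$ and $|v|^2-d$, and $\Pi^\perp=1-\Pi_0-\Pi_1$. Define on $L^2(m)$ the Fourier multiplier
$$H=\lambda+\min(1,|k|)^4\,\Pi_0+\min(1,|k|)^2\,\Pi_1+\Pi^\perp .$$
The fourth power appears because collisions conserve the center of mass. Put $\|u\|_-^2=\E\la u,H^{-1}u\ra$ and
$$E_j=\sup\big\{|\la D^*u,f\ra|\ :\ u\text{ a field of level }j,\ \|u\|_-\le1\big\}.$$
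Our aim is the recursion
\begin{equation}\label{rec}
E_j\le\delta^{-C}\mathsf c+\theta^cE_{j+C}.
\end{equation}

The \emph{charges} of a particle are $q(z)=(v,|v|^2,x)$. A function $u(z;Y)$ supported in a box is \emph{neutral} if $\int u\,(1,q)\,dm$ is negligible. For neutral $u_x$, supported in boxes of side $R$ around the lattice points $x$, duality and the Poincar\'e inequality in boxes give
\begin{equation}\label{neutral}
\Big\|\sum_xu_x\Big\|_-^2\lesssim R^C\sum_x\|u_x\|^2 .
\end{equation}

Given $u$, let $\cR u$ be the field which in each unit cell has the same mass and charges as $u$, and has the form $\one_{Y+z\text{ admissible}}\one_{|v|\le1}\,a(Y)\cdot(1,q(z))$. Typically the excluded part of a cell has volume $r^{1-o(1)}$. The Gram matrix can thus be inverted, up to a negligible error, by $\ell$ terms of a Neumann series. Each term multiplies the norms defining the level by a constant, so $\cR$ preserves tameness.

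We have $\|\cR u\|+\|u-\cR u\|_-\lesssim\|u\|$. We call $u$ \emph{sparse} if, for typical $Y$, its support in each cell has $m$-measure at most $\delta^{0.8}\mu$. In that case $\|\cR u\|\lesssim\delta^{0.4}\|u\|$.

An observable $W$ is \emph{conservative} in a box if
$$\E[W\mid\out,N_{\rm box}]\quad\text{and}\quad\E[W\,q_{\rm box}\mid\out]\quad\text{are negligible.}$$
Here $\out$ is the configuration outside the box, and $N_{\rm box},q_{\rm box}$ are the number of particles and the total charges inside. If $u$ is a neutral field, $D^*u$ is conservative.

If $W$ is tame and conservative, so is $W\circ\Phi_t$, in the box enlarged by $\ell^5(1+|t|)$. Indeed, by finite speed of propagation, the evolution outside the large box is typically a function of the exterior of the small box. The conservation laws then express the number and charges in the large box as affine functions of those in the small one.

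\begin{Lem}\label{repr}
Let $W_x$ have level $j$ and be conservative in the box of side $R\le\delta^{-2}$ around $x$. Then
$$\Big|\Big\la\sum_xW_x,f\Big\ra\Big|\lesssim R^C\Big(\sum_x\|W_x\|^2\Big)^{1/2}E_{j+C}.$$
\end{Lem}

\begin{proof}
Let $\pi$ be the normalized restriction of $m$ to the box. Let $\cK$ generate the following reversible dynamics. Each particle in the box proposes at rate one a new state drawn from $\pi$, and moves there if no overlap results.

Couple two copies with the same clocks and proposals. Each discrepancy disappears at rate $1-o(1)$ and creates new ones at rate $o(1)$, if $N_{\rm box}$ is typical. So $\cK$ has spectral gap at least $1/2$ given $(\out,N_{\rm box})$. With $V_x=\int_0^{\ell^2}e^{s\cK}W_x\,ds$, we get $W_x=-\cK V_x=D^*u_x$ up to a negligible term, where
$$u_x(z;Y)=\int\big(V_x(Y+z)-V_x(Y+z')\big)\,\pi(dz').$$
Here $z$ lies in the box and both insertions must be admissible. Note that $\int u_x\,dm=0$ and $\|u_x\|^2\le2\la V_x,-\cK V_x\ra\lesssim\|W_x\|^2$.

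Let us check that $V_x$ is tame. On the coefficients $D_AF(\emptyset)$, the operator $\cK$ acts as the same reversible dynamics for $A$ alone, plus terms which add particles overlapping the proposal. The first part increases the weight $\exp(a|A|+\beta\sum|v|^2)$ at rate at most $C\beta|A|$. The second has norm at most $C\mu r^d|A|$. Both are absorbed by letting $a$ decrease at speed $C\beta$. Hence $|e^{s\cK}F|_\beta\le|F|_{C\beta(1+s)}$.

Let $a_x=\int u_x\,q\,dm$. Then $\E[a_x\mid\out]=\E[W_x\,q_{\rm box}\mid\out]$ is negligible. Take a fixed bump $\chi$ in space. Subtract from $u_x$ a combination of $\chi v$, $\chi(|v|^2-d)$ and $\nabla\chi$, centered at $x$, with coefficients proportional to $a_x/\mu$, so that the difference is neutral. The differences are bounded by \eqref{neutral}. The subtracted part has squared norm $\|\cdot\|_-^2$ at most
$$\frac C\mu\sum_x\|a_x\|^2+\frac C{\mu L^d}\sum_{|k|\le1}\frac1{|k|^2+\lambda}\Big\|\sum_xe^{ik\cdot x}a_x\Big\|^2\lesssim R^C\sum_x\|W_x\|^2 .$$
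We used \eqref{orth}, and the bound $L^{-d}\sum_{|k|\le1}(|k|^2+\lambda)^{-1}\le C\ell$, valid for $d\ge2$. After normalization, $\sum u_x$ is admissible in the definition of $E_{j+C}$.
\end{proof}

In this lemma and below, a norm smaller than a large fixed power of $r$ is replaced by that power before normalizing. This raises the level by at most one.

Next we write any field in terms of collisions. Consider the collisions $(t,x,v,v_*,\omega)$ with $t\in[0,1]$, under the measure
$$\mu\,\min\big(1,((v-v_*)\cdot\omega)_+\big)\,\cM(v)\cM(v_*)\,dt\,dx\,dv\,dv_*\,d\omega .$$
Let $z,z_*,z',z_*'$ be the states at time $0$ of the four straight lines of such a collision. Put $\bD h=h(z')+h(z_*')-h(z)-h(z_*)$. This vanishes for $h=1$ and $h=q$.

\begin{Lem}\label{coer}
If $u$ is tame and $\|u\|_-\le1$, then $u=\bD^*\bw+\lambda h+u_0$, with $\bw,h,u_0$ tame,
$$\|\bw\|+\sqrt\lambda\,\|h\|\le C\qquad\text{and}\qquad\|u_0\|_-\le r^c .$$
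\end{Lem}

\begin{proof}
We first show that $cH\le\bD^*\bD+\lambda\le CH$, one Fourier mode at a time.

For large $|k|$, integration in $t$ bounds the cross term between two velocities $v_a,v_b$ by the factor $\min(1,2/|k\cdot(v_a-v_b)|)$. By Schur's test the cross terms tend to zero in norm. The four square terms are comparable to $\|h\|^2$.

For bounded $k$, first ignore the offset $r\omega$ between the two particles. The linearized operator with the above cross section is bounded and has a spectral gap \cite{BM}. The form is therefore comparable to $\int_0^1\|\Pi^\perp e^{-itk\cdot v}h\|^2dt$. This is the identity minus a finite rank form. It has no kernel if $k\ne0$, so it is coercive on compact sets of nonzero $k$. As $k\to0$,
$$\Pi^\perp e^{-itk\cdot v}h=\Pi^\perp h-it\,\Pi^\perp(k\cdot v\,\Pi_1h)-\tfrac{t^2}2\,\Pi^\perp((k\cdot v)^2\Pi_0h)+O\big(|k|\,\la h,Hh\ra^{1/2}\big).$$
The functions $1,t,t^2$ are linearly independent, and the last two maps are injective. This gives the comparison. The offset changes $\bD h$ by $O(r)\la h,Hh\ra^{1/2}$.

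Thus $\mathsf U=1-c(\bD^*\bD+\lambda)H^{-1}$ is a strict contraction for $\|\cdot\|_-$ if $c$ is small. With $J=\lfloor\ell\rfloor$, take $h=cH^{-1}\sum_{i<J}\mathsf U^iu$, $\bw=\bD h$ and $u_0=\mathsf U^Ju$.

For tameness, write $\mathsf U=\mathsf U_0+\mathsf U_1$, where $\mathsf U_1$ comes from the hydrodynamic modes with $|k|\le1$ in $H^{-1}$. The operator $\mathsf U_0$ has norm at most $C$ on $L^p(m)$ and on $L^1(e^{\beta|v|^2}m)$. The finite rank operator $\mathsf U_1$ maps these spaces and $L^2(m)$ into one another with polynomial norm. Decompose $\mathsf U^i$ according to its first and last factor $\mathsf U_1$, and use the contraction in between. This gives polynomial bounds for $i\le\ell$.
\end{proof}

\subsection{Fields with thin support}
Fix a field $u$ as in the definition of $E_j$, and apply Lemma \ref{coer}. Discard the collisions with a speed above $\ell$, which is a negligible change. Let $\bw_x$ be the part of $\bw$ whose collision point lies in the unit cell $x$. Put $b_x=\|\bw_x\|+L^{-d/2}$, so that $\sum b_x^2\le C$.

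Until Section \ref{ss:end} we work at a fixed $x$. All kernels are supported within distance $\theta^{-3}$ of $x$. All functions are obtained by a bounded number of the operations of Lemma \ref{stab} and of applications of $\cR$, so they have level $j+C$.

We write $F\sim F'$ if $F-F'$ is an average of sums of boundedly many terms of three kinds:
\begin{itemize}
\item[(I)] $G-G\circ\Phi_t$, with $G$ conservative in a box of side $\theta^{-C}$ around $x$ and $\|G\|\le\delta^{-C}b_x$;
\item[(II)] $D^*((1-Q)g)$, with $\|g\|\le\delta^{-C}b_x$;
\item[(III)] an observable of norm at most $\delta^{1/5}b_x$.
\end{itemize}

We first note that, for a kernel of bounded order with $\|[g]\|\le\delta^{-C}b_x$,
\begin{equation}\label{free}
\Big\|\int|g|\,dm^{\otimes k}\Big\|\le\delta^{1/4}\sqrt\mu\,b_x\quad\Longrightarrow\quad[g]\sim[g]\circ\Phi_t .
\end{equation}
Indeed, subtract from $g$ the kernel with the same integral in which the $k$ particles are placed successively, at random, in the free part of the cell $x$. Then remove the remaining charges by a field of the form $\cR(\cdot)$ with zero mass. The resulting observable is conservative. By \eqref{marg} and Lemma \ref{bern}, the two corrections are of kind (III). In particular \eqref{free} applies to sparse fields of norm $O(b_x)$.

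A field is \emph{thin} if its speeds are at most $\ell$ and, for typical $Y$, its support has Lebesgue measure at most $\sqrt r$. Let $p(w;Y)$ be the probability that a relay attached to $w$ \emph{succeeds} in the presence of $Y$, meaning that its particles have only the prescribed collisions.

\begin{Lem}\label{thin}
If $g$ is thin and $\|g\|\le\delta^{-C}b_x$, then $D^*(gp)\sim0$.

The same holds for a kernel $g(z,w;Y)$ of order two which is thin in $w$, if success also requires that $z$ have no collision. Both statements hold with time reversed.
\end{Lem}

\begin{proof}
Let $\mathfrak g(w,A;Y)$ be $g(w;Y)$ times the density of the auxiliary particles $A$, times the indicator of success. Then $\|\mathfrak g\|\le\delta^{-C}b_x$. By \eqref{tree}, the same bound holds for its marginals.

The relay does not interact with $Y$. Hence $[\mathfrak g]\circ\Phi_{-1}=[\mathfrak g']$, where $\mathfrak g'$ is the same kernel written in the final states. By \eqref{free}, $[\mathfrak g]\sim[\mathfrak g']$.

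Let $Q$ act on the velocity of the bullet. In \eqref{marg} for $[\mathfrak g]-[Q\mathfrak g]$, only sets containing the bullet contribute. Taking $D^*$ first in the other variables shows that this difference is of kind (II). The same applies to $\mathfrak g'$. Therefore
$$[Q\mathfrak g]\sim[Q\mathfrak g'] .$$
The marginal of $Q\mathfrak g$ on the target is $gp$. We show that all other marginals, on both sides, have norm $O(r^c)b_x$. The lemma then follows from \eqref{marg} and Lemma \ref{bern}.

\emph{The target alone, at the final time.} This marginal is bounded by $\mathsf T|g|$, where $\mathsf T$ is the transition operator of the target. It is an average over $t$ of operators $\mathsf T_t$. After conjugation by $\sqrt\cM$, the operator $\mathsf T_t$ changes the velocity at time $t$, with a kernel at most $C\ell\,\one_{|v-v'|\le2}$. So $\mathsf T_t^*\mathsf T_{t'}$ has norm at most $\ell^C$, and a kernel in phase space bounded by $\ell^C|t-t'|^{-d}$. Hence, for every $a>0$,
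$$\|\mathsf T|g|\|^2\lesssim(a+a^{-d}\sqrt r)\|g\|^2 .$$
Take $a=r^{1/4d}$.

\emph{Sets covered by Lemma {\rm\ref{chain}(ii)}.} If the target is kept, the squared norm is at most $r^{-o(1)}\mu^{-1}$ times $\|g\|^2$ or $\|\mathsf T|g|\|^2$. If the target is integrated out, it is at most
$$r^{-o(1)}\mu^{-1}\,\E\Big(\int|g|\,dm\Big)^2\lesssim r^{1/2-o(1)}\|g\|^2 .$$

\emph{Sets containing the bullet and more than $K_1$ scatterers of the adjacent chain.} By Cauchy--Schwarz, $|(Q\mathfrak g)_S|^2\le(Q\one_{\mathfrak g\ne0})_S\,(Q\mathfrak g^2)_S$. In the first factor, integrate the missing particles among the target and the other chain. Each costs at most $1$. Then apply Lemma \ref{chain}(i), and integrate the missing scatterers of the adjacent chain. This gives
$$(Q\one_{\mathfrak g\ne0})_S\le C\eta^{-d}r^{K(d-1)}\mu^{K-K_1}\le Cr^2 .$$

For a kernel of order two, keep $z$ as a parameter throughout, including in the proof of \eqref{free}, and take $D^*$ in $z$ at the end. Since $z$ meets no other particle, $D_z$ commutes with the flow.
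\end{proof}

\subsection{Reduction of the collision terms}\mbox{}

\smallskip\noindent{\bf Step 1. Collisions in the clear.}
For a collision and a configuration $Y$ put $p=p_-\,p_0\,p_+$. Here $p_0$ is the indicator that the four lines avoid the flow of $Y$ on $[0,1]$. The factor $p_-$ is the probability of success of a backward relay on $[-1,0]$, attached to $z_*$ in the presence of $z$. The factor $p_+$ is that of a relay on $[1,2]$, attached to $z'_*$ in the presence of $z'$. We claim that
\begin{equation}\label{clear}
D^*\bD^*(\bw_xp)\sim0 .
\end{equation}

Let $g$ be the density of $\bw_xp$ with respect to $m\otimes m$ in the incoming states at time $0$. Let $g'$ be its density in the outgoing states at time $1$. Both kernels are thin in their second variable and have norm at most $\delta^{-1/2}b_x$. For $F_1=F\circ\Phi_1$ and $p_0=1$, the quantity
$$F_1(Y+z+z_*)-F_1(Y+z')-F_1(Y+z_*')+F_1(Y)$$
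is the second difference of $F$ at $\Phi_1Y$ in the two outgoing particles. This means that
$$D^*g-D^*\bD^*(\bw_xp)=(D^*g')\circ\Phi_1 .$$
Now \eqref{clear} follows from \eqref{free} and Lemma \ref{thin}.

\smallskip\noindent{\bf Step 2. Isolated particles.}
It remains to treat the neutral function $\bD^*(\bw_x(1-p))$. Split it as
$$u^{\rm na}+u^{\rm iso}+u^{\rm cold}+u^{\rm hot}$$
according to $z$ and $Y$. The first part is where $Y+z$ is not admissible. Otherwise, consider the flow of $Y+z$.
\begin{itemize}
\item We call $z$ \emph{isolated} if no particle comes within $\rho$ of it during $[-1,2]$.
\item We call $z$ \emph{cold} if some particle does, with relative speed at most $\rho$, and neither of the two collides during $[-1,\theta^{-1}+3]$.
\item We call $z$ \emph{hot} in the remaining cases.
\end{itemize}
Clusters violating (a) contribute a negligible amount and are omitted. The parts $u^{\rm na},u^{\rm cold},u^{\rm hot}$ are sparse, since $z$ must lie in a tube of radius $\rho$ around a trajectory of $Y$.

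Condition a collision on one of its four lines. Fix a set $A$ of particles which stays at distance $\rho$ from this line. By \eqref{hit}, except with probability $\lesssim\theta^c$, the other three lines stay at distance $r\theta^{-1/2}$ from $A$ and the relative speed of the pair is at least $\theta$. By Lemma \ref{chain}(iii), both relays then succeed, again except with probability $\lesssim\theta^c$. Cauchy--Schwarz in the collision parameters and Lemma \ref{vac} give
\begin{equation}\label{isol}
\|u^{\rm iso}\|\lesssim\theta^cb_x .
\end{equation}

\smallskip\noindent{\bf Step 3. Hot particles.}
For a field $y$, let $y_t$ be its transport along the trajectory of the marked particle. This is an isometry. We have
\begin{equation}\label{transport}
\|(D^*y)\circ\Phi_{-t}-D^*y_t\|\lesssim\delta^{0.4}\|y\| .
\end{equation}
To see this, call the difference $F$ and pair it with itself. Write $Y=Y'+A$, where $A+z$ is the cluster of $z$, and put $F_t=F\circ\Phi_t$. We get
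$$\|F\|^2=\int\E\Big[y\,\Big(\big(F(Y'_t+A_t)-F(Y_t')\big)-\big(F_t(Y'+A)-F_t(Y')\big)\Big)\Big]dm(z).$$
Apply Cauchy--Schwarz and \eqref{insert} to each difference. Since $z$ is always integrated, \eqref{tree} gives $w^*(S)\le C\delta^{0.9}$. This proves \eqref{transport}.

Let $\bar u$ be the average of $u_t^{\rm hot}$ over $t\in[0,\theta^{-2}]$. It is sparse. By \eqref{free} and \eqref{transport}, $D^*u^{\rm hot}\sim D^*\bar u$.

Along a trajectory, a particle can be hot only within time $C\theta^{-1}$ of one of two kinds of events. These are the collisions in its cluster, and the starts of its encounters at distance $\rho$ with relative speed above $\rho$. There are $\lesssim1$ such events. Cauchy--Schwarz in $t$ therefore gives, after summing over the cells,
\begin{equation}\label{hot}
\Big\|\sum_x\bar u\Big\|^2\lesssim\theta\,\Big\|\sum_xu^{\rm hot}\Big\|^2\lesssim\theta .
\end{equation}

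\smallskip\noindent{\bf Step 4. Cold particles.}
A cold group does not disperse by itself, so we break it with an extra particle. For typical $Y$ the support of $u^{\rm cold}$ has $m$-measure $\lesssim\mu^2\rho^{2d}=r^{2-o(1)}$. Hence $D^*u^{\rm cold}$ equals $\sum_{z\in Z}u^{\rm cold}(z;Z-z)$ up to a term of kind (III). For the same reason, this sum typically has $\lesssim1$ nonzero terms.

Put $s=\theta^{1/8}$ and $\vartheta=s^{1/4}$. Let $z\in Z$ be cold, with velocity $v$. Choose uniformly $t\in[0,\theta^{-1}]$, $t_0\in t+[0.4,0.6]$ and $s'\in[s/2,s]$. Choose $\omega,\zeta$ as for a relay attached to $z$.

Let $\Gamma$ be the connected component of $z$ at time $t_0$, two particles being neighbors if their distance is at most $\rho_1/2$. It contains the companion of $z$. We declare failure unless all velocities in $\Gamma$ are within $s^3$ of $v$. Let $w\in\Gamma$ maximize $x_w\cdot\omega$. At time $t$, insert a particle $b$ with velocity $\zeta+(v_w\cdot\omega-s')\omega$, aimed to reach $x_w+r\omega$ at time $t_0$. Its density with respect to $m$ is at most $\theta^{-C}\delta^{-1}$. Remove it at time $t+1$.

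The experiment \emph{succeeds} if the following hold:
\begin{itemize}
\item a backward relay on $[t-1,t]$ and a relay on $[t+1,t+2]$, both attached to $b$, succeed;
\item the first collision of $b$ is the intended one, and its final speed is at most $\ell$;
\item just after its last collision, $b$ is connected by steps of length at most $\rho_1$ to two other particles, which are at distance at most $\rho_1$ from each other and have relative speed at least $s^2$.
\end{itemize}
Let $\bar p$ be the probability of success.

\begin{Lem}\label{cold}
We have $\|u^{\rm cold}(1-\bar p)\|\lesssim\theta^cb_x$ and $D^*(u^{\rm cold}\bar p)\sim0$.
\end{Lem}

\begin{proof}
\emph{Probability of failure.} By Lemma \ref{vac} we may work in vacuum, with at most $Cn_0$ particles. Except for a fraction $\lesssim\theta/s^4=\theta^{1/2}$ of the times $t$, every particle within distance $\ell^3$ of $z$ at time $t-1$ has velocity within $s^4$ of $v$. This ball contains an empty spherical shell whose radius and width are at least $\ell^{5/2}$. Only the particles inside the shell matter during $[t-1,t+2]$. Call them slow. Until $t_0$ their velocities stay within $s^3$ of $v$.

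Take $t_0$ as the origin of time, and use the frame in which $w$ is then at rest at the origin. The velocity of $b$ is $ae-s'\omega$, with $e\perp\omega$ a unit vector. Let $\bar x$ be the center of mass of $\Gamma$. Except with probability $\lesssim\vartheta$,
$$a\ge\vartheta,\qquad|(x_i-x_j)\cdot\omega|\ge\vartheta|x_i-x_j|,\qquad|(x_i-\bar x)\wedge\omega|\ge\vartheta|x_i-\bar x|$$
for all slow $i,j$.

As long as the velocity of $b$ along $e$ is at least $a$, conservation of energy bounds all other velocity components by $2s$. A contact of $b$ with a slow particle $i\ne w$ at time $t'$ requires $a|t'|/2\le2|x_i|$. The relative displacement along $\omega$ is then at most $16s|x_i|/a\ll\vartheta|x_i|$. If $i\in\Gamma$, its initial separation from $b$ along $\omega$ is at least $r+\vartheta|x_i|$. If $i\notin\Gamma$, this separation is at least $\vartheta|x_i|-r\gg r$. In both cases there is no contact.

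Further contacts with $w$ are possible. They require $(at'/2)^2+(r-4st')_+^2\le r^2$, hence $0<t'\le32rs/a^2$. At such a contact $b$ is ahead of $w$ in the direction $e$, so its velocity along $e$ increases. The previous bounds therefore hold at all times. Moreover every impulse on $w$ makes an angle $O(s/a)\ll\vartheta$ with $-\omega$, and the first one has size at least $s/2$.

During these contacts $\Gamma$ meets no other particle, and its members move by $O(rs^2/a^2)$. We have $|x_w-\bar x|\ge\vartheta\diam\Gamma/(2n_0)$. So the angular momentum of $\Gamma$ about its center of mass ends up at least $cs\vartheta^2\diam\Gamma/n_0$. Two neighbors in $\Gamma$ must then have relative speed at least $cs\vartheta^2/n_0^3\ge s^2$.

Finally, for $0.4\le|t'|\le2$ the same estimates keep $b$ at distance $c\vartheta^2$ from all slow particles. By Lemma \ref{chain}(iii) the two relays fail with probability $\lesssim r^c$. This proves the first claim.

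\emph{Effect of a success.} Fix $t$. Let $g(b;\Phi_tZ)$ be the sum over $z\in Z$ of $u^{\rm cold}(z;Z-z)$, times the density of $b$, times the conditional probability of success. Let $g'$ be its transport to time $t+1$. Then $\|g\|^2=\|g'\|^2\le\theta^{-C}\delta^{-1}b_x^2$. With $W=\int g\,dm$ and $W'=\int g'dm$, we have
\begin{equation}\label{kick}
D^*g+W=(D^*g'+W')\circ\Phi_1 .
\end{equation}

The field $g$ is thin, because $b$ must hit one of $\lesssim1$ trajectories. The field $g'$ is thin too. Indeed, run backward, $b$ must pass within $r^{1-o(1)}$ of a close encounter with relative speed at least $s^2$. Typically there are at most $\mu\theta^{-C}$ such encounters in the region. Each lasts a time $r^{1-o(1)}$ and accounts for Lebesgue measure $r^{d-o(1)}$.

By Lemma \ref{thin} and \eqref{free}, both terms with $D^*$ in \eqref{kick} are $\sim0$. Next,
$$\|W'\|^2\le\|g'\|\Big(\int\E\big[\one_{g'(b;Y)\ne0}\,W'(Y)^2\big]dm(b)\Big)^{1/2}.$$
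Apply \eqref{insert}, with $w(A)$ the $m$-measure of those $b$ for which $A+b$ can be the cluster of $b$ in a successful experiment. There are three contributions to $w^*(S)$.
\begin{itemize}
\item If only $b$ is integrated, its last collision must occur during one of the above encounters in $A$. This costs $r^{1-o(1)}$.
\item If $S\ne\emptyset$ and some other particle is integrated too, \eqref{tree} gives $C\delta^{1.8}$.
\item If $S=\emptyset$, the cluster contains a cold pair at time $t$. This costs $r^{2-o(1)}$.
\end{itemize}
Hence $\|W'\|\lesssim\theta^{-C}\delta^{0.4}b_x$, and $W\sim0$.

The average of $W\circ\Phi_t$ over $t$ is $\sum_z(u^{\rm cold}\bar p)(z;Z-z)$. The second claim follows by applying \eqref{free} for each $t$.
\end{proof}

\subsection{Proof of Proposition \ref{res}}\label{ss:end}
For a function $y(z;Y)$ let $y^{\rm na}$ be its non-admissible part, and put $\cX y=y-(1-\cR)y^{\rm na}$. This is a field, and $\cX u=u$. Apply $\cX$ to the identity of Lemma \ref{coer}. The term $\lambda h$ contributes $\lesssim\sqrt\lambda\|f\|\le\mathsf c$ to $\la D^*u,f\ra$. The term $u_0$ contributes at most $r^cE_{j+C}$.

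Steps 1--4 show that $D^*\cX\bD^*\bw_x\sim D^*u_x'$, where
$$u'_x=\big[u^{\rm iso}+\cR(u^{\rm na}+u^{\rm hot}+u^{\rm cold})\big]+(1-\cR)\bar u+(1-\cR)\big(u^{\rm cold}(1-\bar p)\big).$$
Here we used that $D^*\cR y$ is of kind (III) for sparse $y$ of norm $O(b_x)$. The three terms are neutral, the first one in a box of side $C\ell$. By \eqref{neutral}, \eqref{isol}, \eqref{hot} and Lemma \ref{cold},
$$\Big\|\sum_xu_x'\Big\|_-\lesssim\theta^c .$$

By \eqref{cost} and \eqref{orth}, the terms of kinds (I) and (II), summed over $x$, contribute at most $\delta^{-C}\mathsf c$. In (II) we may replace $(1-Q)g$ by $(1-\cR)(1-Q)g$. Indeed a kick changes the mean charges by $O(\eta^2)$, and $\eta\|f\|\le\mathsf c$ if $K_0$ is large.

All terms other than those of kind (III) are now conservative in a box of side $\theta^{-C}$. Therefore the sum of the terms of kind (III) is conservative too. By Lemma \ref{repr} it contributes $\lesssim\theta^{-C}\delta^{1/5}E_{j+C}$. This proves \eqref{rec}.

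By Lemma \ref{bern}, $E_j\lesssim\|f\|\le L\mathsf c$ at every level. Iterating \eqref{rec} $C\ell^{0.02}$ times gives $E_j\le\delta^{-C}\mathsf c$ for bounded $j$.

It remains to apply the proof of Lemma \ref{repr} to the translates of $R_0$, in boxes of side $\ell^7/\delta$. Two points must be checked.

First, $\E[R_0\mid\out,N_{\rm box}]$ is negligible. To see this we use the cluster move of \cite{DK}. Let $\iota$ be the reflection under which $R_0$ is odd. Join two particles if one overlaps the mirror image of the other. Reflect every component which meets the ball on which $R_0$ depends. This is a measure preserving involution, and it changes the sign of $R_0$. By (b), it typically moves only particles inside the box.

Second, consider the charges $a_x$. They are local functions, so \eqref{orth} holds for $a_x-\E a_x$ by \eqref{poinc} and Lemma \ref{bern}. The mean $\E a_0=\E[R_0\,q_{\rm box}]$ has no momentum component by assumption, and no energy component by symmetry. Its position component produces the function $\mu^{-1}\E a_0\cdot\nabla(\chi*w(\cdot/L))$. The gradient gains a factor $1/L$, which compensates $H^{-1/2}\le\lambda^{-1/2}\le L$.

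Returning to mean free path units, we obtain
$$\mathsf v^2=\la R,f\ra\le\delta^{-C}L^{d/2}\|R_0\|\,(\mathsf v+\|R\|).$$
Since $\|R\|\lesssim L^{d/2}\|R_0\|$ by \eqref{poinc}, the proposition follows. \qed

\section{Tightness and identification of the limit}\label{s:end}

We use mean free path units. Fix $\phi$ as in \eqref{xi}; it is evaluated at $x/L$, as are its derivatives. Put $\phi^\Delta=(\nu\Delta\varphi,\kappa\Delta\psi)$. We call \emph{grid} the set of multiples of $k_0=\lfloor\min(\sqrt L,\ell)\rfloor$ in $[0,TL^2]$.

We use two standard inequalities for the stationary noisy process, see \cite{KLO}:
\begin{equation}\label{KV}
\E\Big(\int_0^tF\,ds\Big)^2\le Ct\,\la F,(t^{-1}-\cG)^{-1}F\ra,\qquad\E\sup_{t'\le t}\Big(\int_0^{t'}\cS F\,ds\Big)^2\le Ct\,\cE(F).
\end{equation}
The first is Dynkin's formula for the resolvent. The second is the forward--backward martingale estimate, and it extends to all $F\in L^2$ because $\cS$ is bounded.

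We also use the Rademacher--Menshov bound. If $\E(X_i-X_j)^2\le a|i-j|$ for $i,j\le J$, then $\E\max_i(X_i-X_0)^2\le CaJ\log^2(2J)$.

\subsection{The martingale problem for the noisy system}
Put
$$h_1=\nabla\varphi:\tilde A+\frac2{d+2}\nabla\psi\cdot(\tilde B-\kappa v),\qquad h_2=\cL^{-1}(v\cdot\nabla h_1-h_{\phi^\Delta}).$$
The definitions of $\nu$ and $\kappa$ ensure that $h_2$ exists. Then $h=h_\phi+h_1/L+h_2/L^2$ satisfies
$$(v\cdot\nabla_x-\cL)h=L^{-2}h_{\phi^\Delta}+O(L^{-3}),$$
with an error of polynomial growth in $v$.

Apply Proposition \ref{corr} to $\sigma=L\Delta h$, cut off at speed $\ell$. Put $\tilde R=R+\Sigma(\bar\sigma+L\cL h)$; the last term is $O(r)$ per particle. All observables being centered, we find
\begin{equation}\label{dyn}
\begin{aligned}
\Big(\Sigma h+\frac{G+G'}L\Big)\Big|_0^t={}&\int_0^t\Big(\frac{\Sigma h_{\phi^\Delta}}{L^2}+\Sigma\,O(L^{-3})+\frac{\tilde R}L+\cS\Big(\Sigma h+\frac{G'}L\Big)\Big)ds\\
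&+M_t\Big(\Sigma h+\frac{G'}L\Big)+\frac{M_t(G)}L .
\end{aligned}
\end{equation}
We show that, apart from $\Sigma h_\phi$, the first drift term and the last martingale, everything is $o(\sqrt N)$ in probability, uniformly on the grid.

The observable $\Sigma(h-h_\phi)+(G+G')/L$ has variance $O(N/L^2)$, and the grid has $o(L^2)$ points. So Chebyshev's inequality suffices for it. Next, $\cE(\Sigma h+G'/L)=o(N/L^2)$, because $Q\to1$ strongly and $h_\phi$ is smooth in $v$. The corresponding drift and martingale are handled by \eqref{KV} and Doob's inequality. The term $O(L^{-3})$ is bounded directly.

We turn to $\tilde R$. Up to $O(1/L)$, the function $\sigma$ is linear in $\nabla\varphi$ and $\nabla\psi$, which we may convolve with a radial bump $\chi$. By linearity and covariance,
$$\tilde R=\int\Big(\sum_{a,b}\partial_a\varphi_b(x/L)\,\tau_xR_{ab}+\sum_a\partial_a\psi(x/L)\,\tau_xR_a\Big)dx+R_1 .$$
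Here $\|R_1\|^2\le e^{-cn}N/L^2$, so $R_1$ can be integrated in absolute value. The local observables $R_{ab}$ and $R_a$ transform as a tensor and a vector under the symmetries of the cube. Their squared norms are at most $e^{-cn}\mu$.

Since $\nabla\cdot\varphi=0$, only the $R_{ab}$ with $a\ne b$ and the differences $R_{aa}-R_{11}$ appear. Each of these is odd under a reflection. They are even under $-\mathrm{Id}$, hence uncorrelated with the momentum.

The observable $R_a$ is odd under a reflection too. It becomes uncorrelated with the momentum after we subtract $\beta\,\Sigma(\chi v_a)$, where $|\beta|\le e^{-cn}$ does not depend on $a$. The subtracted terms contribute to \eqref{dyn} the increment of $\beta\,\Sigma(\chi*\psi(\cdot/L))$. The Poincar\'e inequality \eqref{poinc} gives exponential concentration for this bounded linear statistic. So its contribution is $O(\beta\ell\sqrt N)$ on the grid.

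Proposition \ref{res} now applies. With \eqref{KV}, it shows that the integral of the main part of $\tilde R/L$ over a time $1\le t\le L^2$ has variance at most $\delta^{-C}e^{-cn}Nt/L^2$. Since
$$\ell^2\,\delta^{-C}e^{-cn}=\exp\big(O(\ell^{0.98})-c\ell^{0.99}\big)\longrightarrow0,$$
the Rademacher--Menshov bound disposes of this term.

For the noisy system we have thus shown that, uniformly for $\tau L^2$ on the grid,
\begin{equation}\label{mp}
\xi_\tau(\phi)-\xi_0(\phi)-\int_0^\tau\xi_{\tau'}(\phi^\Delta)\,d\tau'-\frac{M_{\tau L^2}(G)}{L\sqrt N}\longrightarrow0\quad\text{in probability}.
\end{equation}
The same estimates give \eqref{mp} at every fixed time.

The bracket of $M(G)$ is the time integral of the sum, over particles, of the mean square jump of $G$ at a kick. This observable is a tree polynomial of mass $r^{-o(1)}N$. Its mean is at most $4\|DG\|^2\le CN$, and its variance is at most $r^{-o(1)}N=o(N^2)$ by \eqref{mom}. Again by \eqref{mom}, the fourth powers of the normalized jumps have total expectation $r^{-o(1)}/(L^2N)\to0$.

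The martingale central limit theorem therefore applies along subsequences, jointly for finitely many $\phi$. The limits are Brownian motions, independent of the initial field. By \eqref{mp}, the process observed on the grid is tight with continuous limits. On Fourier modes, every limit is an Ornstein--Uhlenbeck process with the drift of \eqref{SF}. It is stationary, and its one-time law is the equilibrium white noise. This determines the covariance of the Brownian motions, which is therefore that of \eqref{SF}.

\subsection{Return to the deterministic system}
By Proposition \ref{shadow}, the deterministic field observed on the grid has the same limit. It remains to bound its oscillation on each of the $O(L^2/k_0)$ intervals between grid points.

Free transport contributes at most $\int_0^{k_0}|\Sigma(v\cdot\nabla_xh_\phi)|\,dt$. Its fourth moment is $O(N^2k_0^4/L^4)$. After the union bound, the probability that it exceeds $a\sqrt N$ is $O(a^{-4}k_0^3/L^2)$, which tends to zero.

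Collisions contribute $(r/L)\sum_c(\sigma_+(c)-\sigma_-(c))$, with $\sigma_\pm\ge0$ of polynomial growth. This contribution has mean zero. Apply Lemma \ref{trace} to $\sigma_\pm$, and \eqref{poinc} to the compensators. Up to a term negligible in $L^1$, the centered sum of $\sigma_\pm$ over an interval $I\subset[0,k_0]$ has variance at most $r^{-o(1)}N|I|$.

Use the Rademacher--Menshov bound on a mesh of step $1/N$, and monotonicity between mesh points. The probability that the collisional contribution exceeds $a\sqrt N$ on a given interval is at most $a^{-2}r^{2-o(1)}k_0/L^2$. The sum over all intervals tends to zero.

Hence $\xi^\eps(\phi)$ is tight for every $\phi$, with the finite dimensional limits found above. Mitoma's criterion \cite{Mi} states that tightness for every test function implies tightness of the distribution-valued process. This completes the proof of Theorem \ref{main}. \qed

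\end{document}
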